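\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nC}{\mathbf{C}}
\newcommand{\nP}{\mathbf{P}}
\newcommand{\nA}{\mathbf{A}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\CB}{\mathrm{CB}}
\newcommand{\hS}{\widehat{\Sigma}}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Murphy's law for higher secant varieties]{Murphy's law and nonexistence of Ulrich sheaves for higher secant varieties of Veronese varieties}
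\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every reduced equidimensional singularity defined over $\Qb$ occurs, up to smooth factors, on a secant variety of a Veronese variety. This holds in each fixed degree $d\geq 3$, and also for the Veronese embeddings of each fixed $\nP^n$ with $n\geq 5$. As a consequence, some of these secant varieties carry no Ulrich sheaf of any rank and have no admissible determinantal representation. The main tool is a local isomorphism between the cone over a secant variety and the deformation to the normal cone of a scheme of Cayley--Bacharach configurations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Higher secant varieties and their singularities}
We work over $\nC$. Let $V$ be a vector space of dimension $n+1$, let $\nP^n=\nP(V)$ be its space of one-dimensional quotients, and let $v_d\colon \nP^n\hookrightarrow \nP(S^dV)$ be the Veronese embedding. Its \emph{$k$-th secant variety} is
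\[ \Sigma_k(n,d):=\overline{\bigcup_{p_1,\dots,p_{k+1}\in \nP^n}\langle v_d(p_1),\dots,v_d(p_{k+1})\rangle}\ \subseteq\ \nP(S^dV). \]
It parametrizes the forms of degree $d$ that are limits of sums of $k+1$ powers of linear forms.

For $n=1$ and for $d=2$ these are the rank loci of Hankel matrices and of symmetric matrices, and they are normal and Cohen--Macaulay. Kanev \cite{Kan} proved the same for $k=1$, and Ein, Niu and Park \cite{ENP} proved it for the $k$-th secant variety of any smooth curve embedded by a complete linear system of large degree. The question whether every $\Sigma_k(n,d)$ is arithmetically Cohen--Macaulay goes back to Geramita \cite{Ger}; see also \cite{Oed}.

Our main result determines which singularities occur. Following Vakil \cite{Vak}, we say that two pointed schemes $(X,x)$ and $(Y,y)$ have the same \emph{singularity type} if
\[ \widehat{\sO}_{X,x}[[u_1,\dots,u_a]]\cong \widehat{\sO}_{Y,y}[[v_1,\dots,v_b]] \quad\text{for some } a,b\geq 0. \]

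\begin{introthm}\label{thm:A}
Let $Y$ be a reduced equidimensional scheme of finite type over $\Qb$, and let $y\in Y(\nC)$. In each of the following cases there is a $k$ such that $\Sigma_k(n,d)$ has a point with the singularity type of $(Y_{\nC},y)$:
\begin{enumerate}
\item $d\geq 3$ is fixed and $n$ is sufficiently large;
\item $n\geq 5$ is fixed and $d$ is sufficiently large.
\end{enumerate}
\end{introthm}

Secant varieties of Veronese varieties are integral and defined over $\mathbf{Q}$, so no other types can occur. The bound $d\geq 3$ is also optimal. In particular, already for cubic forms and already for forms in six variables, secant varieties can fail to be unibranch, normal or Cohen--Macaulay. The same singularities appear on the orbit closures of the Fermat cubics (Corollary \ref{cor:fermat}).

Vakil called statements of this kind \emph{Murphy's law} and proved them for many moduli spaces. Jelisiejew \cite{Jel} proved a version up to retraction for Hilbert schemes of points. Those spaces represent functors, so their local rings are accessible by deformation theory. A secant variety is defined as a closure, and the difficulty is to control all the ways in which a given form is a limit of sums of powers.

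\subsection{Ulrich sheaves and determinantal representations}
An \emph{Ulrich sheaf} on a projective variety $X$ is a nonzero coherent $\sO_X$-module whose pushforward under a finite linear projection $X\to\nP^{\dim X}$ is a trivial bundle. Such sheaves give determinantal formulas for powers of the Chow form \cite{ES}, and they correspond to the admissible determinantal representations of $X$ \cite[Theorem 4.7]{KS}. Eisenbud and Schreyer \cite{ES} asked whether they always exist. Anghel \cite{An1} recently found surfaces of general type on which they do not, and Lopez \cite{Lop} extended this to all higher dimensions.

For secant varieties the known results are positive. Every $\Sigma_k(1,d)$ has an Ulrich sheaf of rank one \cite{RS}. Agostini, Kummer and Park \cite{AKP} proved the same for every proper $k$-th secant variety of a smooth curve with a $k$-very ample embedding. This fails in higher dimension, even for projective space and even if all ranks are allowed.

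\begin{introthm}\label{thm:B}
Assume that $d\geq 3$ is fixed and $n$ is sufficiently large, or that $n\geq 5$ is fixed and $d$ is sufficiently large. Then for some $k$ the variety $\Sigma_k(n,d)$ has a local ring with no nonzero finitely generated maximal Cohen--Macaulay module. In particular, $\Sigma_k(n,d)$ has no Ulrich sheaf and no admissible determinantal representation.
\end{introthm}

We deduce this from Theorem \ref{thm:A} and the recent counterexample to Hochster's small Cohen--Macaulay conjecture \cite{OAI}, which builds on \cite{An2,Che}. Our examples have $k>d$, so the embedding is not $k$-very ample. We do not settle the $k$-very ample range, nor the dimensions $2\leq n\leq 4$.

\subsection{Catalecticants and Cayley--Bacharach schemes}\label{subsec:CB}
From now on we put $r=k+1$ and write $\hS\subseteq (S^dV)^\vee$ for the affine cone over $\Sigma_k(n,d)$. Fix $0\neq x_0\in V$ and view $\nA^n=\{x_0=1\}\subseteq V^\vee$ as a chart of $\nP^n$. For $p\in V^\vee$ let $p^\ell\in (S^\ell V)^\vee$ be evaluation at $p$. Consider
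\[ \mu\colon M:=(\nA^n)^r\times \nA^{r-1}\longrightarrow (S^dV)^\vee,\qquad (p_1,\dots,p_r,a_2,\dots,a_r)\longmapsto \sum_{i=1}^r a_ip_i^d, \]
where $a_1=1$. We call the scheme-theoretic fiber $\CB:=\mu^{-1}(0)$ the \emph{Cayley--Bacharach scheme}. A point $b\in\CB$ is a \emph{circuit} if the $p_i$ are distinct, all $a_i$ are nonzero, and $\sum a_ip_i^d=0$ is the only linear relation among the $p_i^d$ up to scaling. The deformation to the normal cone of $\CB\subseteq M$ is
\[ D:=\overline{\{(b,t,\mu(b)/t)\mid t\neq 0\}}\ \subseteq\ M\times\nA^1\times (S^dV)^\vee, \]
and the last projection is a morphism $\pi\colon D\to\hS$. Recall that the \emph{catalecticant} of $F\in(S^dV)^\vee$ is the map $\Cat_j(F)\colon S^jV\to (S^{d-j}V)^\vee$ given by the pairing $(f,g)\mapsto F(fg)$.

\begin{introthm}\label{thm:C}
Let $b$ be a circuit with set of points $Z\subseteq\nP^n$, and let $(b,0,F)\in D$. Assume that, for some $0<j<d$, the map $\Cat_j(F)$ has rank $r$ and its kernel cuts out $Z$ as a reduced scheme. Then $\pi\colon D\to\hS$ is a local analytic isomorphism at $(b,0,F)$.
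\end{introthm}

Recovering points from the kernel of a catalecticant is Sylvester's method; see \cite{IK}. Limits built from linearly dependent powers were used in \cite{BB,HMV} to construct wild forms. Theorem \ref{thm:C} describes a whole neighborhood of such a limit.

\subsection{Structure of the paper}
In Section \ref{sec:cone} we show that all the singularities of Theorem \ref{thm:A} occur on deformations to normal cones. In Section \ref{sec:local} we prove Theorem \ref{thm:C} and give a criterion for its hypotheses. In Section \ref{sec:surfaces} we construct circuits on surfaces, at which $\CB$ has the singularity type of the deformation space of the surface. Section \ref{sec:proofs} combines these results with Vakil's theorem to prove Theorems \ref{thm:A} and \ref{thm:B}.

\section{Singularity types and deformations to the normal cone}\label{sec:cone}
\noindent This section contains the part of the argument that does not involve secant varieties.

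\subsection{Deformations to the normal cone}
Let $W$ be a closed subscheme, with ideal $I$, of a smooth affine variety $M$. We set
\[ D(W\subseteq M):=\Spec \sO(M)[t,I/t]\longrightarrow M\times\nA^1. \]
For $w\in W(\nC)$, let $\mathcal{T}(W,w)$ be the set of singularity types of $D(W\subseteq M)$ at the closed points over $(w,0)$.

\begin{lemma}\label{lem:invariance}
The set $\mathcal{T}(W,w)$ depends only on the singularity type of $(W,w)$.
\end{lemma}
\begin{proof}
The complete local rings in question are determined by the surjection $\widehat{\sO}_{M,w}\to\widehat{\sO}_{W,w}$. Replacing $W\subseteq M$ by $W\times\nA^1\subseteq M\times \nA^1$, or by $W\times\{0\}\subseteq M\times\nA^1$, multiplies $D(W\subseteq M)$ by $\nA^1$. So it suffices to compare two surjections from the same power series ring onto the same ring. These differ by an automorphism of the source.
\end{proof}

If $M$ is an affine space and $W=\mu^{-1}(0)$ for a polynomial map $\mu$ to a vector space, then $D(W\subseteq M)$ is the closure of $\{(b,t,\mu(b)/t)\mid t\neq0\}$.

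\begin{lemma}\label{lem:translate}
In this situation, let $v$ be a tangent vector to $M$ at $w\in W$, and put $G=d\mu_w(v)$. Then $(w,0,G)\in D(W\subseteq M)$, and every type in $\mathcal{T}(W,w)$ occurs in every analytic neighborhood of this point.
\end{lemma}
\begin{proof}
For $\lambda\in\nC^\times$, the maps
\[ (b,t,F)\mapsto (b,t/\lambda,\lambda F),\qquad (b,t,F)\mapsto \Big(b+tv,\ t,\ F+\frac{\mu(b+tv)-\mu(b)}{t}\Big) \]
are automorphisms of $D(W\subseteq M)$. Their composition takes a point $(w,0,F)$ to $(w,0,\lambda F+G)$. Since $(w,0,0)\in D(W\subseteq M)$, this gives the first claim. Letting $\lambda\to0$ gives the second.
\end{proof}

\subsection{Realization of singularities}
The proof of the next result adapts Tougeron's observation \cite{Tou} that perturbing an equation by the square of its Jacobian ideal can be undone by a change of coordinates.

\begin{proposition}\label{prop:realize}
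Let $Y$ be reduced, equidimensional and of finite type over $\Qb$, and let $y\in Y(\nC)$ be a singular point. There are an affine scheme $W$ of finite type over $\Qb$ and a point $w\in W(\nC)$ such that the type of $(Y_\nC,y)$ belongs to $\mathcal{T}(W_\nC,w)$.
\end{proposition}
\begin{proof}
We may assume that $Y$ is affine. By Noether normalization, $\sO(Y)$ is finite and torsion-free over a polynomial ring $\Qb[x_1,\dots,x_e]$. Choose $x_0\in\sO(Y)$ generating the total ring of fractions over $\Qb(x_1,\dots,x_e)$. Let $f\in\Qb[x_0,\dots,x_e]$ be its monic minimal polynomial, and put $\delta=\partial f/\partial x_0$. Then $\delta$ is a nonzerodivisor on $Y$, and Euler's formula for the dual basis of the trace form gives $\delta\cdot\sO(Y)\subseteq \Qb[x]/(f)$. Hence there are polynomials $g_1,\dots,g_s\in\Qb[x]$ such that
\[ Y=\overline{\{(x,z)\mid \delta\neq 0,\ f=0,\ z_i=g_i/\delta\}}\subseteq \nA^{e+1}\times\nA^s. \]
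Since $y$ is singular, $\delta(y)=0$. Define the integral variety
\[ Y'=\overline{\{(x,z,u)\mid \delta\neq 0,\ u=f/\delta^2,\ z_i=g_i/\delta\}}\subseteq \nA^{e+1}\times\nA^s\times\nA^1. \]
It contains $Y\times\{0\}$. We claim that the analytic germs of $Y'$ and $Y\times\nA^1$ at $(y,0)$ are isomorphic.

Put $\tilde x=(x_0+\delta(x)h,x_1,\dots,x_e)$ for a new variable $h$. By Taylor's formula there are polynomials $\alpha,\beta,\gamma_i$ in $(x,h)$ such that, on $Y'$,
\[ f(\tilde x)=\delta(x)^2(u+h+h^2\alpha),\quad \delta(\tilde x)=\delta(x)(1+h\beta),\quad g_i(\tilde x)=\delta(x)(z_i+h\gamma_i). \]
Let $h=h(x,u)$ be the holomorphic solution of $u+h+h^2\alpha=0$ with $h(x,0)=0$, and put $\tilde z_i=(z_i+h\gamma_i)/(1+h\beta)$. The map $(x,z,u)\mapsto(\tilde x,\tilde z,u)$ preserves $u$ and is the identity on $\{u=0\}$. So it is a local automorphism of the ambient space at $(y,0)$. By the formulas above it sends $Y'\cap\{\delta\neq0\}$, and hence $Y'$, into $Y\times\nA^1$.

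Let $\mathfrak a$ be the ideal of the image in the analytic local ring of $Y\times\nA^1$. The image contains $Y\times\{0\}$, so $\mathfrak a\subseteq(u)$. As $u$ is a nonzerodivisor on $Y'$, we get $\mathfrak a=u\mathfrak a$. Thus $\mathfrak a=0$, which proves the claim.

Now let $W\subseteq\nA^{e+1}$ be defined by $I=(\delta^2,f,\delta g_1,\dots,\delta g_s)$, and let $w=x(y)$. Inverting $\lambda=\delta^2/t$ in $\nC[x][t,I/t]$ gives $\nC[x][f/\delta^2,g_i/\delta][\lambda^{\pm1}]$. So $Y'\times\nC^\times$ is an open subset of $D(W\subseteq\nA^{e+1})$. Its point $((y,0),1)$ lies over $(w,0)$, because $t=\delta^2/\lambda$.
\end{proof}

\section{Local structure of secants of Veronese varieties}\label{sec:local}
\noindent Here we prove Theorem \ref{thm:C} and show how to find points where it applies. We keep the notation of Section \ref{subsec:CB}.

\subsection{The local isomorphism}

\begin{proof}[Proof of Theorem \ref{thm:C}]
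We construct an inverse of $\pi$ on a small analytic neighborhood $\Omega$ of $F$ in the reduced variety $\hS$. Let $\Omega^\circ\subseteq\Omega$ be the dense subset of linear combinations of $r$ powers.

The rank of $\Cat_j$ is at most $r$ on $\hS$, so we may assume that it equals $r$ on $\Omega$. Then the kernels $Q_j\subseteq S^jV$ and $Q_{d-j}\subseteq S^{d-j}V$ of $\Cat_j$ and of its transpose form vector bundles on $\Omega$. If $F'=\sum_{i=1}^r c_iq_i^d$ lies in $\Omega^\circ$, then
\begin{equation}\label{eq:cat}
\Cat_j(F')=\sum_{i=1}^r c_i\, q_i^j\otimes q_i^{d-j}
\end{equation}
has rank $r$. Therefore all $c_i$ are nonzero, the $q_i^j$ form a basis of $Q_j^\perp$, and the $q_i^{d-j}$ form a basis of $Q_{d-j}^\perp$. In particular, the $q_i$ are $r$ distinct base points of $Q_j$.

\medskip\noindent
\textbf{Step 1}: \emph{The points.} Let $\mathcal Z\subseteq\Omega\times\nP^n$ be the base scheme of $Q_j$. It is proper over $\Omega$, and its fiber over $F$ is the reduced scheme $Z$. After shrinking $\Omega$, it is a disjoint union of pieces $\mathcal Z_i\subseteq \Omega\times U_i$ that are finite over $\Omega$, where $U_1,\dots,U_r\subseteq\nA^n$ are disjoint neighborhoods of the points of $Z$. By Nakayama's lemma we may assume that each $\mathcal Z_i\to\Omega$ is a closed embedding.

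Over $\Omega^\circ$ there are $r$ base points, so the image of each $\mathcal Z_i$ contains $\Omega^\circ$. Since $\Omega$ is reduced, $\mathcal Z_i\to\Omega$ is an isomorphism. We obtain holomorphic maps $p_i\colon\Omega\to U_i$, whose values at $F$ are the points of $b$. Moreover, every expression of $F'\in\Omega^\circ$ as a combination of $r$ powers has the form $F'=\sum c_i\,p_i(F')^d$.

\medskip\noindent
\textbf{Step 2}: \emph{The parameter $t$.} The catalecticant is a perfect pairing between the bundles $S^jV/Q_j$ and $S^{d-j}V/Q_{d-j}$. Let $\beta$ be the inverse pairing between their duals $Q_j^\perp$ and $Q_{d-j}^\perp$. By continuity, $p_1^j$ and $p_1^{d-j}$ are sections of these duals on all of $\Omega$. So
\[ t:=\beta(p_1^j,p_1^{d-j}) \]
is holomorphic on $\Omega$. By \eqref{eq:cat} it equals $1/c_1$ on $\Omega^\circ$.

\medskip\noindent
\textbf{Step 3}: \emph{The coefficients.} On $\Omega^\circ$ the ratios $a_i=c_i/c_1$ satisfy
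\begin{equation}\label{eq:coeff}
\sum_{i=2}^r a_i\,p_i(F')^d=t(F')F'-p_1(F')^d.
\end{equation}
Since $b$ is a circuit, $p_2^d,\dots,p_r^d$ are linearly independent near $F$. By Cramer's rule the $a_i$ extend holomorphically to $\Omega$, and \eqref{eq:coeff} holds there.

Suppose that $t(F)\neq0$. Then $F$ is a combination of the $p_i(F)^d$, so the $p_i(F)^j$ are independent by \eqref{eq:cat}. This is impossible, because the relation given by $b$, applied to $x_0^{d-j}S^jV$, is a relation among them. Hence $t(F)=0$, and \eqref{eq:coeff} shows that the $a_i(F)$ are the coefficients of $b$.

\medskip
We have built a holomorphic map $\rho(F')=(p(F'),a(F'),t(F'),F')$ with $\rho(F)=(b,0,F)$. It sends $\Omega^\circ$, and hence $\Omega$, into $D$. Clearly $\pi\circ\rho=\mathrm{id}$. By the last assertion of Step 1, $\rho\circ\pi$ fixes every point near $(b,0,F)$ with $t\neq0$. These points are dense in the reduced space $D$, so $\rho\circ\pi=\mathrm{id}$ near $(b,0,F)$.
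\end{proof}

\subsection{A criterion}
From now on we fix $d\geq 3$ and
\[ j:=\lfloor d/2\rfloor+1,\qquad\text{so that}\quad j>d-j\geq 1. \]
For $Z=\{p_1,\dots,p_r\}\subseteq\nA^n$, let $R_\ell\subseteq\nC^r$ and $I_\ell\subseteq S^\ell V$ be the image and the kernel of the evaluation map $S^\ell V\to\nC^r$.

\begin{proposition}\label{prop:criterion}
Let $b$ be a circuit with set of points $Z$. Assume the following:
\begin{itemize}
\item[(i)] $\dim R_j+\dim R_{d-j}=r$, and $I_j$ cuts out $Z$ as a scheme.
\item[(ii)] For some $m$ with $2m\leq j$ and $m\leq d-j$, there are $e_1,\dots,e_c\in I_m$ whose differentials are independent at each point of $Z$.
\item[(iii)] There is a partition $Z=Z_1\sqcup\dots\sqcup Z_c$ such that each $Z_\lambda$ imposes independent conditions on forms of degree $d-j-m$.
\end{itemize}
Then every type in $\mathcal{T}(\CB,b)$ occurs on $\Sigma_{r-1}(n,d)$, at a form for which $\Cat_j$ has rank $r$.
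\end{proposition}
\begin{proof}
By (ii) there are tangent vectors $v_i$ to $\nA^n$ at $p_i$ such that $\partial_{v_i}e_\lambda(p_i)$ is $1$ for $p_i\in Z_\lambda$ and $0$ otherwise. Let $G=d\mu_b(v_1,\dots,v_r,0)$, so that $G(h)=\sum a_i\,\partial_{v_i}h(p_i)$. By Lemma \ref{lem:translate}, it suffices to check the hypotheses of Theorem \ref{thm:C} at $(b,0,G)$. Note that $\hS\setminus\{0\}$ is smooth over $\Sigma_{r-1}(n,d)$.

Give $\nC^r$ the nondegenerate pairing $\langle \xi,\eta\rangle=\sum a_i\xi_i\eta_i$, and write $\partial f=(\partial_{v_i}f(p_i))_i$. Then
\begin{equation}\label{eq:G}
G(fg)=\langle\partial f,g|_Z\rangle\qquad\text{for } f\in I_\ell,\ g\in S^{d-\ell}V.
\end{equation}
Let $E$ be the ideal $(e_1,\dots,e_c)$. The vector $\partial(ge_\lambda)$ agrees with $g$ on $Z_\lambda$ and is zero elsewhere. So (iii) shows that $\partial\colon E_\ell\to\nC^r$ is surjective for $\ell\geq d-j$.

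Let $Q=\ker\Cat_j(G)$. Pairing with $E_{d-j}$ in \eqref{eq:G} gives $Q\subseteq I_j$, and then
\[ Q=\{f\in I_j\mid \partial f\in R_{d-j}^\perp\}. \]
Thus $Q$ has codimension $\dim R_j+\dim R_{d-j}=r$ in $S^jV$.

The surjectivity of $\partial$ on $E_j$ also gives $Q+E_j=I_j$. Moreover, $Q$ contains $e_\lambda^2\cdot S^{j-2m}V$ for all $\lambda$. Together with (i), these two facts show that the zero set of $Q$ is $Z$.

It remains to show that the differentials of the elements of $Q$ span the cotangent space at each $p\in Z$. Since $Q+E_j=I_j$, it is enough to obtain $de_1,\dots,de_c$. Say $p\in Z_\lambda$, and let $\kappa\neq\lambda$. By (iii) the ideal of $Z_\kappa$ is $(d-j-m+1)$-regular. So some form $g$ of degree $j-m$ vanishes on $Z_\kappa$ but not at $p$. Then $ge_\kappa\in Q$, which gives $de_\kappa$. Finally, choose $f=\sum g_\kappa e_\kappa\in E_j$ with $\partial f=(1,\dots,1)$. This vector lies in $R_{d-j}^\perp$ because $\mu(b)=0$, so $f\in Q$. Since $g_\lambda(p)=1$, we also obtain $de_\lambda$.
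\end{proof}

\section{Cayley--Bacharach schemes and deformations of surfaces}\label{sec:surfaces}
\noindent The goal of this section is to find circuits that satisfy Proposition \ref{prop:criterion} and at which we know the singularity type of $\CB$.

\subsection{Circuits on a surface}
Let $S$ be a smooth projective surface with $H^1(\sO_S)=0$ and with very ample canonical bundle $K$. By Kodaira vanishing and Serre duality,
\begin{equation}\label{eq:H1}
H^1(S,K^\ell)=0\qquad\text{for all }\ell\in\mathbf Z.
\end{equation}
Let $\nu\geq1$ and set
\[ L=K^{2\nu},\qquad A_1=K^{d\nu},\qquad A_2=K^{d\nu-1},\qquad\text{so that}\quad L^d=K\otimes A_1\otimes A_2. \]
Fix an embedding $S\subseteq\nP^n$ with $\sO_S(1)=L$ and normal bundle $N$. It may be degenerate and need not be linearly normal. We call it \emph{suitable} if:
\begin{itemize}
\item[(a)] $H^1(\sI_S(\ell))=0$ for $\ell\in\{d-j,j,d\}$, and $\sI_S(j)$ is globally generated;
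\item[(b)] $H^1(S,N\otimes A_i^{-1})=0$ for $i=1,2$;
\item[(c)] the map $H^0(\sI_S(d))\to H^0(S,N^\vee\otimes L^d)$, $f\mapsto df$, is surjective.
\end{itemize}
Let $s_i\in H^0(A_i)$ be general sections. Their common zero scheme $Z=\{p_1,\dots,p_r\}$ is reduced, with $r=A_1\cdot A_2$. Choose $x_0$ so that $Z\subseteq\nA^n$. Write $\sI_Z\subseteq\sO_S$ for the ideal sheaf of $Z$ in $S$. It has the Koszul resolution
\begin{equation}\label{eq:koszul}
0\longrightarrow K\otimes L^{-d}\longrightarrow A_1^{-1}\oplus A_2^{-1}\longrightarrow\sI_Z\longrightarrow0.
\end{equation}
The next two lemmas are forms of the classical Cayley--Bacharach duality; compare \cite{GH}.

\begin{lemma}\label{lem:circuit}
If the embedding is suitable, then $Z$ is the set of points of a circuit $b$, and condition {\rm(i)} of Proposition \ref{prop:criterion} holds.
\end{lemma}
\begin{proof}
Let $\ell\in\{d-j,j,d\}$. By (a) and \eqref{eq:H1} we have $\nC^r/R_\ell\cong H^1(\sI_Z\otimes L^\ell)$. By \eqref{eq:H1}, \eqref{eq:koszul} and Serre duality, this space is dual to the cokernel of
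\[ \bigoplus_{i=1,2}H^0(L^{d-\ell}\otimes A_i^{-1})\xrightarrow{(s_1,s_2)} H^0(L^{d-\ell}). \]
Again by \eqref{eq:H1} and \eqref{eq:koszul}, the cokernel is the image of $H^0(L^{d-\ell})$ in $\nC^r$.

For $\ell=j$ we get $\dim R_j+\dim R_{d-j}=r$. For $\ell=d$ we see that the $p_i^d$ satisfy exactly one relation. It is the residue formula $\sum_i\operatorname{Res}_{p_i}\big(f/(s_1s_2)\big)=0$ for $f\in H^0(K\otimes A_1\otimes A_2)$, whose coefficients are all nonzero.

Finally, the bundles $L^j\otimes A_i^{-1}$ are positive powers of $K$, so $\sI_Z\otimes L^j$ is globally generated. By (a), it follows that $I_j$ cuts out $Z$ in $\nP^n$.
\end{proof}

Thus $H^1(\sI_Z\otimes L^d)\cong\nC$, and the connecting map from $H^0(L^d|_Z)=\nC^r$ is $\eta\mapsto\sum a_i\eta_i$.

\begin{lemma}\label{lem:pairing}
Let $\sE$ be a vector bundle on $S$ with $H^1(\sE\otimes A_i^{-1})=0$ for $i=1,2$, and let $o\in H^1(\sI_Z\otimes\sE)$. If every homomorphism $g\colon\sE\to L^d$ sends $o$ to zero in $H^1(\sI_Z\otimes L^d)$, then $o=0$.
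\end{lemma}
\begin{proof}
The connecting map $H^1(\sI_Z\otimes\sE)\to H^2(K\otimes L^{-d}\otimes\sE)$ of \eqref{eq:koszul} is injective and natural in $\sE$. So the image of $o$ is sent to zero in $H^2(K)$ by every $g$. It vanishes by Serre duality.
\end{proof}

\subsection{Deformations of the circuit}
We show that any deformation of $Z$ which preserves the relation is carried by a deformation of $S$.

\begin{theorem}\label{thm:deform}
If the embedding is suitable, then $(\CB,b)$ has the singularity type of the universal deformation space $\Def(S)$.
\end{theorem}
\begin{proof}
For a local Artinian $\nC$-algebra $T$, let $\mathcal G(T)$ be the set of triples $(S_T,s_{1,T},s_{2,T})$. Here $S_T\subseteq\nP^n_T$ is an embedded deformation of $S$, and $s_{i,T}$ is a lift of $s_i$ to the corresponding power of $\omega=\omega_{S_T/T}$. Since $H^1(\sO_S)=0$, we have $\sO_{S_T}(1)\cong\omega^{2\nu}$. By \eqref{eq:H1}, sections of powers of $\omega$ lift along every small extension. Hence $\mathcal G$ is prorepresentable, and it is smooth over $\Def(S)$.

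The zero scheme $Z_T$ of $(s_{1,T},s_{2,T})$ consists of $r$ sections of $S_T$. The relative version of \eqref{eq:koszul} gives $H^1(\sI_{Z_T}(d))\cong H^2(\omega)\cong T$. So the connecting map $T^r\to T$ is a relation among these sections that lifts $(a_i)$. It is unique once we normalize $a_1=1$. This defines a morphism from $\mathcal G$ to the formal completion of $\CB$ at $b$, and it suffices to prove that this morphism is smooth.

Let $T'\to T$ be a small extension with kernel $\nC\varepsilon$. Take a triple in $\mathcal G(T)$ and a lift $(p'_i,a'_i)\in\CB(T')$ of its image. Let $Z'\subseteq\nP^n_{T'}$ be the union of the $p_i'$. By the definition of $\CB$,
\begin{equation}\label{eq:relation}
\sum_{i=1}^r a_i'f'(p_i')=0\qquad\text{for all } f'\in S^dV\otimes T'.
\end{equation}

\noindent
\textbf{Step 1}: \emph{There is a lift $S'$ of $S_T$ containing $Z'$.} Cover $\nP^n$ by affine open sets $U_\alpha$ on which $S$ is empty or defined by a regular sequence. Lift the equations of $S_T$ on $U_\alpha$ to $T'$. Their values at the $p_i'$ lie in $\nC\varepsilon$, so we can correct them to vanish on $Z'$. This gives local lifts $S'_\alpha$ containing $Z'\cap U_\alpha$. On overlaps they differ by sections $o_{\alpha\beta}$ of $\sI_Z\otimes N$. The class $o\in H^1(\sI_Z\otimes N)$ of this cocycle is the obstruction to the existence of $S'$.

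Let $f\in H^0(\sI_S(d))$. By (a) it lifts to a form over $T$ vanishing on $S_T$, and we lift this further to a form $f'$ over $T'$. Then $f'|_{S'_\alpha}=\varepsilon h_\alpha$ for a section $h_\alpha$ of $L^d$ on $S\cap U_\alpha$. Up to a global sign, $h_\beta-h_\alpha=df(o_{\alpha\beta})$. So the $h_\alpha$ restrict to a single vector $\eta\in H^0(L^d|_Z)$, and $\pm df(o)$ is the image $\sum a_i\eta_i$ of $\eta$ under the connecting map. Since $\varepsilon\eta_i=f'(p_i')$, equation \eqref{eq:relation} gives $df(o)=0$.

By (c), every homomorphism $N\to L^d$ has the form $df$. So (b) and Lemma \ref{lem:pairing} give $o=0$.

\medskip\noindent
\textbf{Step 2}: \emph{The $s_{i,T}$ lift to sections on $S'$ vanishing on $Z'$.} Choose any lift $s_1'$ of $s_{1,T}$. Then $s'_1|_{Z'}=\varepsilon\eta$ with $\eta\in H^0(A_1|_Z)$. Let $o\in H^1(\sI_Z\otimes A_1)$ be the image of $\eta$ under the connecting map.

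A homomorphism $g\colon A_1\to L^d$ is a section of a power of $K$, so it lifts to a section $g'$ on $S'$. By (a) and Nakayama's lemma, $g's_1'\in H^0(\sO_{S'}(d))$ is the restriction of a form of degree $d$. Now \eqref{eq:relation} gives $\sum a_i(g\eta)_i=0$, that is, $g(o)=0$. By \eqref{eq:H1} and Lemma \ref{lem:pairing}, $o=0$. So $\eta$ extends to a section $\tilde\eta\in H^0(A_1)$, and $s_1'-\varepsilon\tilde\eta$ vanishes on $Z'$. The same argument applies to $s_2$.

\medskip
The zero scheme of the two corrected sections consists of $r$ sections and contains $Z'$, so it equals $Z'$. By uniqueness, its normalized relation is $(a_i')$. This gives the required element of $\mathcal G(T')$.
\end{proof}

\subsection{Existence of suitable embeddings}

\begin{proposition}\label{prop:exist}
Let $S$ be as above. In each of the following cases there is a suitable embedding $S\subseteq\nP^n$ for which $Z$ satisfies conditions {\rm(ii)} and {\rm(iii)} of Proposition \ref{prop:criterion}:
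\begin{enumerate}
\item $d\geq3$ is fixed and $n$ is sufficiently large;
\item $n\geq5$ is fixed and $d$ is sufficiently large.
\end{enumerate}
\end{proposition}
\begin{proof}
$(1)$ We first show that the complete embedding $S\subseteq\nP^{n_0}=\nP(H^0(L))$ is suitable for $\nu\gg0$. It is projectively normal and cut out by quadrics \cite{Mum}, which gives (a).

Let $\Delta\subseteq S\times S$ be the diagonal. The bundle $N^\vee\otimes L$ is the kernel of the map from $H^0(L)\otimes\sO_S$ to the first jets of $L$. Therefore
\begin{equation}\label{eq:conormal}
N^\vee\otimes L=\pr_{2,*}(\sI_\Delta^2\otimes\pr_1^*L).
\end{equation}
By Serre duality and the Leray spectral sequence, the dual of $H^1(N\otimes A_i^{-1})$ embeds in
\[ H^1\big(S\times S,\ \sI_\Delta^2\otimes (K^{2\nu}\boxtimes K^{(d-2)\nu+2-i})\big). \]
Since $d\geq3$, the bundle $K^2\boxtimes K^{d-2}$ is ample. So this group vanishes for $\nu\gg0$, which gives (b).

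For (c), consider the finite injective map
\[ \iota\colon S\times S\longrightarrow\Sym^dS,\qquad (x,x')\longmapsto x+(d-1)x'. \]
We claim that the image of $\sO_{\Sym^dS}\to\iota_*\sO_{S\times S}$ contains $\iota_*\sI_\Delta^2$. Away from $\Delta$ the map $\iota$ is an immersion, since in local coordinates $x'$ is the barycenter of the $d-1$ points near it. At a point of $\Delta$, use local coordinates on $S$ and put $w=x-x'$. The barycenter $\bar z=\frac1d\sum z_i$ is a symmetric function of $(z_1,\dots,z_d)\in S^d$, and $(\iota^*\bar z,w)$ are coordinates on $S\times S$. For a homogeneous polynomial $P$ of degree $e\geq2$,
\[ \iota^*\sum_{i=1}^dP(z_i-\bar z)=\frac{(d-1)^e+(-1)^e(d-1)}{d^e}\,P(w). \]
The coefficient is nonzero because $d\geq 3$. This proves the claim on completed local rings, which suffices.

The bundle $K^{\boxtimes d}$ descends to an ample line bundle on $\Sym^dS$, and the sections of its $2\nu$-th power are $S^dH^0(L)$. By the claim and Serre vanishing, for $\nu\gg0$ every section of $\sI_\Delta^2\otimes(L\boxtimes L^{d-1})$ has the form $\iota^*f$ with $f\in S^dH^0(L)$. Restricting to $\Delta$ shows that $f$ vanishes on $S$. Under \eqref{eq:conormal} these sections form $H^0(N^\vee\otimes L^d)$, and $\iota^*f=\frac1d\sum_ix_i\otimes\partial f/\partial x_i$ corresponds to $df/d$. This gives (c).

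Fix such a $\nu$, which determines $n_0$ and $r$. For $n\geq n_0+r$, embed $\nP^{n_0}$ linearly in $\nP^n$. This adds copies of $L$ to $N$, and the embedding remains suitable by \eqref{eq:H1} and projective normality. Take $m=1$ and $c=r$. Let $e_1,\dots,e_r$ be independent linear forms vanishing on $\nP^{n_0}$, and let $Z_\lambda=\{p_\lambda\}$. Then (ii) and (iii) hold.

\medskip\noindent
$(2)$ Take $\nu=1$ and embed $S$ in $\nP^5\subseteq\nP^n$ by a general projection. This embedding does not depend on $d$, so it is suitable for $d\gg0$ by Serre vanishing and Serre duality.

Fix $m$ such that $\sI_S(m)$ is globally generated. Since $S$ has codimension at least three, three general forms $e_1,e_2,e_3\in H^0(\sI_S(m))$ have independent differentials along $Z$. This gives (ii) for $d\gg0$, with $c=3$.

Put $\ell=d-j-m$. Then $L^\ell\otimes A_i^{-1}$ is a negative power of $K$, so $H^0(\sI_Z\otimes L^\ell)=0$ by \eqref{eq:H1} and \eqref{eq:koszul}. For $d\gg0$ we get
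\[ \dim R_\ell=h^0(K^{2\ell})=\tfrac12d^2(K\cdot K)+O(d),\qquad r=d(d-1)(K\cdot K), \]
and hence $\dim R_\ell\geq\lceil r/3\rceil$. Now $Z$ is a general hyperplane section of the irreducible curve $\{s_1=0\}$ embedded by $|A_2|$. By the uniform position theorem \cite[Chapter III, \S1]{ACGH}, any two subsets of $Z$ of the same cardinality impose the same number of conditions on forms of degree $\ell$. So every subset with at most $\lceil r/3\rceil$ points imposes independent conditions. Any partition of $Z$ into three such subsets satisfies (iii).
\end{proof}

\section{Singularities and Ulrich sheaves on secants of Veronese varieties}\label{sec:proofs}
\noindent We can now complete the proofs of Theorems \ref{thm:A} and \ref{thm:B}.

\subsection{Murphy's law}
We use Vakil's theorem in the following form.

\begin{theorem}[{\cite[Theorem 1.1 and Section 4]{Vak}}]\label{thm:vakil}
Let $W$ be a scheme of finite type over $\Qb$, and let $w\in W(\nC)$. There is a smooth complex projective surface $S$, with $K_S$ very ample and $H^1(\sO_S)=0$, such that $\Def(S)$ has the singularity type of $(W_\nC,w)$.
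\end{theorem}

Vakil works with schemes of finite type over $\mathbf Z$. This covers $\Qb$, because a scheme over a number field is also a scheme over $\mathbf Q$, whose complexification is the disjoint union of its conjugates.

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may assume that $y$ is a singular point. By Proposition \ref{prop:realize}, its type lies in $\mathcal T(W_\nC,w)$ for some $W$ over $\Qb$. Let $S$ be the surface given by Theorem \ref{thm:vakil}. In either case of the theorem, Proposition \ref{prop:exist} and Lemma \ref{lem:circuit} give a suitable embedding $S\subseteq\nP^n$ and a circuit $b$ satisfying the hypotheses of Proposition \ref{prop:criterion}.

By Theorem \ref{thm:deform}, $(\CB,b)$ has the type of $\Def(S)$, and hence of $(W_\nC,w)$. Lemma \ref{lem:invariance} gives $\mathcal T(\CB,b)=\mathcal T(W_\nC,w)$. By Proposition \ref{prop:criterion}, the type of $(Y_\nC,y)$ occurs on $\Sigma_{r-1}(n,d)$.
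\end{proof}

\begin{corollary}\label{cor:fermat}
Every singularity type as in Theorem \ref{thm:A} occurs, for some $r$, on the orbit closure $\overline{\mathrm{GL}_r\cdot(z_1^3+\dots+z_r^3)}$.
\end{corollary}
\begin{proof}
For $d=3$ we have $j=2$, and the proof above realizes the type at a cubic $F\in\hS$ with $\operatorname{rank}\Cat_2(F)=r$. So the smallest subspace $U\subseteq V^\vee$ with $F\in S^3U$ has dimension $r$. The cubics with this property form an open subset of $\hS$, which is a homogeneous fiber bundle over the Grassmannian of such subspaces. Its fiber is open in $\hS\cap S^3U$, taken with the reduced structure. Projecting $V^\vee$ onto $U$ shows that $\hS\cap S^3U$ is the closure of the sums of $r$ cubes of elements of $U$. This is the orbit closure of the Fermat cubic.
\end{proof}

\subsection{Nonexistence of Ulrich sheaves}
We need one local ring without maximal Cohen--Macaulay modules.

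\begin{theorem}[{\cite[Theorem 1.2]{OAI}; a complete proof is also in \cite{An3}}]\label{thm:small}
Let $X$ be a smooth complex projective surface and $H$ an ample, globally generated divisor with $K_X^2-8\chi(\sO_X)>2H^2$. Then the completion $\widehat R$ of $R=\bigoplus_{\ell\geq0}H^0(X,\ell H)$ at the vertex has no nonzero finitely generated maximal Cohen--Macaulay module.
\end{theorem}

Such pairs exist over $\Qb$. The Hirzebruch--Kummer surface of exponent $7$ attached to the complete quadrangle has a very ample divisor, defined over $\Qb$, with $H^2=5\cdot7^3$ and $K_X^2-8\chi(\sO_X)=13\cdot7^3$ \cite{An1,An3}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Apply Theorem \ref{thm:A} to the vertex of $\Spec R$ for this pair. We get a point $F$ on some $\Sigma=\Sigma_k(n,d)$ and an isomorphism
\[ \widehat\sO_{\Sigma,F}[[u_1,\dots,u_a]]\cong\widehat R[[v_1,\dots,v_b]]. \]
Suppose that $\sO_{\Sigma,F}$ has a nonzero finitely generated maximal Cohen--Macaulay module. Completing it and adjoining the $u_i$ gives such a module $P$ over $\widehat R[[v_1,\dots,v_b]]$. The $v_i$ are part of a system of parameters, so they form a regular sequence on $P$. Then $P/(v_1,\dots,v_b)P$ is a nonzero finitely generated maximal Cohen--Macaulay $\widehat R$-module. This contradicts Theorem \ref{thm:small}.

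An Ulrich sheaf on $\Sigma$ is Cohen--Macaulay with support $\Sigma$, so its stalk at $F$ would be a module of the kind just excluded. Hence $\Sigma$ has no Ulrich sheaf. By \cite[Theorem 4.7]{KS}, it has no admissible determinantal representation.
\end{proof}

\end{document}
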